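\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}

\def\AA{\mathbb{A}}\def\CC{\mathbb{C}}\def\PP{\mathbb{P}}\def\OO{\mathbb{O}}
\def\Gm{\mathbb{G}_m}
\def\cA{\mathcal{A}}\def\cD{\mathcal{D}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}\def\cI{\mathcal{I}}\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}\def\cQ{\mathcal{Q}}\def\cS{\mathcal{S}}\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}\def\cY{\mathcal{Y}}
\def\sC{\mathsf{C}}\def\sD{\mathsf{D}}\def\sE{\mathscr{E}}\def\sN{\mathscr{N}}
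\def\bI{\mathbf{I}}\def\bJ{\mathbf{J}}\def\bP{\mathbf{P}}\def\bO{\mathbf{O}}
\def\frg{\mathfrak{g}}\def\frc{\mathfrak{c}}\def\frj{\mathfrak{j}}\def\frk{\mathfrak{k}}
\def\fm{\mathfrak{m}}\def\fo{\mathfrak{o}}\def\fA{\mathfrak{A}}\def\fE{\mathfrak{E}}
\def\dG{G^{\vee}}\def\dB{B^{\vee}}\def\e{\epsilon}\def\s{\sigma}\def\hs{\heartsuit}
\def\ot{\otimes}\def\wt{\widetilde}\def\wh{\widehat}
\def\Fl{\mathrm{Fl}}\def\Bun{\mathrm{Bun}}\def\Bet{\mathrm{Bet}}
\def\muSh{\mu\mathrm{Sh}}\def\cHom{\mathcal{H}om}\def\cEnd{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\Frac}{Frac}
\newcommand{\lr}[1]{(\!(#1)\!)}

\title[Wild Langlands duality for affine Springer fibers]{Wild geometric Langlands duality for elliptic homogeneous affine Springer fibers}
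\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\psi$ be an elliptic homogeneous element, of any positive slope, in the loop Lie algebra of an almost simple group. We show that the category of microlocal sheaves supported on the affine Springer fiber $\Fl_\psi$ is equivalent to the category of coherent sheaves on the wild Betti space of the dual group that are supported on finitely many Springer fibers. For elliptic $\psi$, this proves the mirror symmetry conjecture of Bezrukavnikov, Boixeda Alvarez, McBreen and Yun and determines the image of their embedding.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Microlocal sheaves on affine Springer fibers}
Let $G$ be an almost simple complex group with dual group $\dG$, and let $\psi\in\frg\lr{t}$ be homogeneous of slope $\nu=d/m>0$. Bezrukavnikov, Boixeda Alvarez, McBreen and Yun \cite{BBAMY} realize the affine Springer fiber $\Fl_\psi$, up to homeomorphism, as a conical Lagrangian in a space $\cM_\psi$ of wild Higgs bundles on $\PP^1$. They also attach to $\psi$ a positive braid $\beta$ and a stack $\cM(\beta)$ of Stokes data. Form this stack for $\dG$, and put
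\[
\cS_{\Bet}=\cM(\beta)\times_{[\dG/\dG]}[\cU/\dG],\qquad
\cM^{0,\dG}_{\Bet,\psi}=\cM(\beta)\times^{\mathbf R}_{[\dG/\dG]}[\wt\cU/\dG],
\]
where $\wt\cU\to\cU$ is the Springer resolution of the unipotent variety. Their work is motivated by the conjecture \cite[Conj.~1.4.1, 5.0.2]{BBAMY} that there is a fully faithful functor
\begin{equation}\label{conj}
\muSh_{\Fl_\psi}(\cM_\psi)\hookrightarrow\mathrm{IndCoh}(\cM^{0,\dG}_{\Bet,\psi}).
\end{equation}
This is at once a wildly ramified Langlands correspondence and a mirror symmetry statement. Our microlocal sheaves have complex coefficients and microstalks of finite total dimension. The precise definition is recalled in \S\ref{ss:mush}.

\subsection{Summary of main results}

\begin{theorem}\label{th:main}
Suppose that $\psi$ is elliptic. Then $\cM^{0,\dG}_{\Bet,\psi}$ is a smooth Deligne--Mumford stack, and there is an equivalence
\[
\muSh_{\Fl_\psi}(\cM_\psi)\simeq\bigoplus_{\s\in\cS_{\Bet}(\CC)/\simeq}D^b_\s(\cM^{0,\dG}_{\Bet,\psi}).
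\]
Here $D^b_\s$ denotes bounded coherent complexes supported set-theoretically on the Springer fiber over $\s$. In particular the conjecture \eqref{conj} holds for elliptic $\psi$.
\end{theorem}

There is no restriction on the type of $G$ or on the numerator $d$. The theorem combines two results about $\cD$-modules, which we state for simply connected $G$.

The space $\cM_\psi$ is a twisted cotangent bundle of a stack $\cY$ of $G$-bundles with Iwahori level at $0$ and deep level at $\infty$. Let $\sC$ be the derived category of $\psi$-twisted $\cD$-modules on $\cY$ with microsupport in $\Fl_\psi$ (Definition \ref{d:C}). Let $\cS$ be the stack of $\dG$-connections on $\Gm$ with irregular class $\psi$ at $\infty$ and a regular singularity with unipotent monodromy at $0$. Let $\wt\cS\to\cS$ be its Springer resolution.

\begin{theorem}\label{th:dR}
The category $\sC$ is the direct sum of its generalized Hecke eigencategories $\sC_\s$, for $\s\in\cS(\CC)/\!\simeq$. For every $\s$ there is an equivalence $\sC_\s\simeq D^b_\s(\wt\cS)$. It intertwines the central and Wakimoto functors at $0$ with tensor product by the tautological vector bundles and line bundles.
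\end{theorem}

\begin{theorem}\label{th:micro}
There is a $t$-exact equivalence $\sC\simeq\muSh_{\Fl_\psi}(\cM_\psi)$.
\end{theorem}

In particular every connection in $\cS$ occurs. If its monodromy at $0$ is regular unipotent, it corresponds to exactly one irreducible object.

The equivalence is constructed one block at a time. We do not treat non-elliptic $\psi$, where reducible connections appear, nor the wrapped category.

\subsection{Relation to earlier results}
The closest result is \cite{BBAMY2}. It treats slope $1$, which is not elliptic, and identifies a full subcategory of microlocal sheaves with the coherent sheaves supported on one Springer fiber. A generalization to slopes $1/m$ is announced there. Jin and Yun \cite{JY} prove mirror symmetry for the affine Toda systems, a different family of wild Hitchin spaces.

Eigensheaves for particular wild connections are studied in \cite{Zhu,JKY,CY,Yi}, and for irreducible tame connections in \cite{Fa}. Like most of these works, we rely on the construction of Beilinson and Drinfeld \cite{BD}.

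Several other ideas are borrowed. Generating the automorphic category by opers with apparent singularities, and deducing multiplicity one from the fundamental group and the global functions of the spectral side, are modelled on the proof of the unramified correspondence \cite{GLC2,GLC5}. Lemma \ref{l:int} is the properness of the space of oper structures on an irreducible connection, as in \cite{Ar}. Lemma \ref{l:exact} adapts an argument of Gaitsgory \cite{Ga2}. Our lattices are a version of the Kazhdan filtration \cite{GG}. The microlocal Riemann--Hilbert correspondence for perverse sheaves is due to \cite{An,Wa}, and is globalized in \cite{CKNS}.

\subsection{Outline of the proof}
In \S\ref{s:aut} we show that $\sC$ is a Calabi--Yau category. In \S\ref{s:op} we write a set of compact generators of the ambient category as global sections of coherent families of eigensheaves over the coarse space $S$ of $\cS$. It follows that each block $\sC_\s$ is described by a Calabi--Yau algebra which is finite over a completed local ring of $S$.

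In \S\ref{s:proof} we determine this algebra. Serre duality makes a power of its discriminant a global function on $S$, and such functions are constant. The Wakimoto functors then turn the algebra into a separable algebra on $\wt\cS$, and a fundamental group computation shows that it is a matrix algebra.

In \S\ref{s:micro} we pass to microlocal sheaves. The main point is that the objects of $\sC$ are automatically regular, which we deduce from an index computation.

\section{The automorphic category}\label{s:aut}

Until \S\ref{ss:end}, $G$ is simply connected. Throughout, $\psi$ is elliptic.

\subsection{The space $\cM_\psi$}\label{ss:geom}
We follow the notation of \cite[\S2]{BBAMY}. Thus $X=\PP^1$, $U=X\setminus\{0,\infty\}$ and $\tau=t^{-1}$. The loop algebra $\frg\lr\tau$ has Moy--Prasad pieces $\frg_{i/m}$, with $\psi\in\frg_{d/m}$, and $\bP_\infty$ is the parahoric subgroup with Lie algebra $\frg_{\le0}$. The centralizer $\frc$ of $\psi$ is the Lie algebra of the twist of a maximal torus $T$ by a regular element $w$ of order $m$. Ellipticity means that $\frc_0=0$, so that
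\[F=T^w/Z(G)\]
is a finite abelian group. Let $f_1,\dots,f_r$ be generators of the invariant polynomials, of degrees $d_j$.

Let $\bJ\subset\bP_\infty^+$ be the group of \cite[\S2.11]{BBAMY}, with Lie algebra $\frj$, dual lattice $\frj^\vee$ and additive character $\psi$. For even $d$ it depends on a maximal isotropic subspace, which we take to be $T^w$-stable. This is possible because $m$ is then odd, so no root lies in the $w$-orbit of its negative.

Put $\cY=\Bun_G(\bJ;\bI_0)$. By \cite[Thm.~2.8.1, Prop.~2.11.1]{BBAMY}, the twisted cotangent bundle $\cM=\cM_\psi$ of $\cY$ is a smooth symplectic algebraic space, of dimension $2N$ say. The Hitchin map $f:\cM\to\cA$ is a proper flat integrable system. A torus $\Gm$ acts, with weight $d$ on the symplectic form, and contracts $\cA$ to a point $a_\psi$. The reduced central fiber $\Lambda$ is homeomorphic to $\Fl_\psi$. So $\Lambda$ and $\cM$ are connected.

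Let $\cL$ and $\cL_0$ be the pullbacks of the anticanonical bundles of $\Bun_G(\bI_0)$ and $\Bun_G$. Both have square roots, which we linearize for $F\times\Gm$. The bundle $\cL$ is ample on the affine flag variety, hence on $\Lambda$, and hence $f$-ample by contraction.

\begin{lemma}\label{l:section}
The map $f$ has a section. Hence $\cO(\cM)=\cO(\cA)$, and $f^{-1}(a_\psi)$ is generically reduced along a component $\Lambda_0$. The group $F$ acts on $\cM$ over $\cA$, and has a free orbit in $\Lambda$.
\end{lemma}
\begin{proof}
Kostant's section gives an everywhere regular Higgs bundle on $\AA^1\times\cA$. It has a unique flag at $0$. At $\infty$ it is locally conjugate into $\psi+\frc_{<0}$, by Hensel's lemma. The reduced space of compatible level structures is thus a $T^w$-torsor over the affine space $\cA$, and is trivial. This gives the section.

The stabilizer in $T^w$ of the point of the section over $a_\psi$ lies in the regular centralizer over $\CC[\![t]\!]$. That group is the product of $Z(G)$ and a pro-unipotent group, so the stabilizer is $Z(G)$.
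\end{proof}

Choose an open finite union of Birkhoff strata $\cY_0\subset\cY$ containing the image of $\cM$. Adding a deep level structure at $\infty$, write $\cY_0=[Z/K]$. Here $K$ is a unipotent quotient of $\bJ$, and $Z$ is a smooth variety on which $\cL$ is ample \cite{Ka}. If $\mu:T^*Z\to\frk^*$ is the moment map, then $\cM=\mu^{-1}(\psi)/K$. On the open stratum $Z^\circ$ the group $K$ acts freely, with quotient a variety.

Let $\Gm$ act on $T^*Z$ by the induced action, multiplied by the dilation of weight $d$. Then
\begin{equation}\label{limit}
\text{every point of $\mu^{-1}(0)$ has a limit as $s\to0$.}
\end{equation}
Indeed, $\Gm$ contracts $\bP_\infty$ to its Levi subgroup, so bundles with full level structure at $\infty$ have limits. A covector killed by $\mu$ is an element of $\frj^\vee\subset\frg_{<d/m}$, and this space is contracted to $0$.

\subsection{Lattices and microsupport}
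Let $\sD$ be the derived category of $(K,\psi)$-equivariant $\cD$-modules on $Z$. It is a full subcategory of the derived category of all $\cD_Z$-modules. It is also the category of twisted $\cD$-modules on the whole of $\cY$, because $\psi$ is nontrivial on the automorphism group of any point outside the image of $\cM$.

For a vector bundle $\cV$ on $\cY_0$, let $\Ind\cV=(\cD_Z\ot\cV)\ot^L_{U\frk}\psi$. Put
\[
\cG_k=\Ind\cL^{1/2-k},\qquad \Phi_k=R\Hom(\cG_k,-)=R\Gamma(\cY_0,-\ot\cL^{k-1/2}).
\]
Since $\cL$ is ample and $K$ is unipotent, the $\cG_k$ with $k$ in any sufficiently long interval generate $\sD$. Their thick closure consists of the bounded coherent complexes.

A \emph{family} over a finite type space $Y$ is a coherent $(K,\psi)$-equivariant $\cD_Z\boxtimes\cO_Y$-module $\cP$. Let $\cP^\sharp$ be its pullback along
\[Z\times\Gm\to Z,\qquad (z,\e)\mapsto\e^{-1}z.\]
Put $\hbar=\e^d$. Then $\cP^\sharp$ is $(K,\psi/\hbar)$-equivariant and $\Gm$-equivariant. Let $\cD_\hbar$ be the algebra generated by $\cO_Z[\e]$ and $\hbar T_Z$.

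A \emph{lattice} is a coherent $K\rtimes\Gm$-stable $\cD_\hbar\boxtimes\cO_Y$-submodule $\cP_\hbar\subset\cP^\sharp$ with $\cP_\hbar[\e^{-1}]=\cP^\sharp$. Lattices exist. The reduction $\gr\cP=\cP_\hbar/\e$ is a $K$-equivariant coherent sheaf on $\mu^{-1}(\psi)\times Y$, that is, a coherent sheaf on $\cM\times Y$. Its support and cycle do not depend on the lattice.

\begin{defn}\label{d:C}
A family is \emph{proper} if $\gr\cP$ is supported on $\Lambda\times Y$. Let $\sC^\hs$ be the category of proper families over a point, and let $\sC\subset\sD$ consist of the bounded complexes with cohomology in $\sC^\hs$. For $\cF\in\sC^\hs$, let $[\cF]$ be the cycle of $\gr\cF$, and $\mult\cF$ its multiplicity along $\Lambda_0$.
\end{defn}

Generic freeness, the Artin--Rees lemma, coherence of proper direct images and the theorem on formal functions hold for families, with the usual proofs after passing to a good filtration. Proper families are closed under subquotients, extensions, pullbacks and proper higher direct images. In a proper family flat over a smooth connected curve, the cycle of the fibers is constant.

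\begin{lemma}\label{l:wt}
Let $Y$ be affine, and let $\cP_\hbar$ be any coherent $\cD_\hbar\boxtimes\cO_Y$-module with the above equivariance. Then $H^*(\cY_0,\cP_\hbar\ot\cL^{k-1/2})$ is bounded below, for the grading in which $\deg\e=1$.
\end{lemma}
\begin{proof}
Take a stable good filtration by the order of differential operators. Its associated graded is an equivariant coherent sheaf $\cH$ on $T^*Z\times\AA^1\times Y$, supported over $\mu^{-1}(0)$. As $K$-cohomology is computed by a finite Chevalley complex, it suffices to bound the weights in $H^*(\cH)$. We may assume that $Y$ is smooth.

By \eqref{limit}, the attracting strata $i:\Sigma\hookrightarrow T^*Z\times\AA^1\times Y$ cover the support of $\cH$. The local cohomology along $\Sigma$ has an exhaustive filtration with quotients $R\Gamma(\Sigma,i^!\cH\ot\mathrm{Sym}^jN_\Sigma)$. Functions on $\Sigma$ have nonnegative degree, and so does $N_\Sigma$ along the fixed locus. This gives a bound independent of $j$.
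\end{proof}

So the graded Nakayama lemma applies to these groups. The same proof works for $Z\times Z$ and for $Z\times X^n$.

\begin{cor}\label{c:basic}
\begin{enumerate}
\item For a family $\cP$ over an affine base and $k\gg0$, the complex $\Phi_k(\cP)$ lies in degree $0$. It has a filtration with associated graded $H^0(\gr\cP\ot\cL^{k-1/2})$. If $\gr\cP=0$, then $\cP=0$.
\item If $\cV^\sharp$ extends to an equivariant vector bundle across $\e=0$, then $\Ind\cV$ lies in degree $0$.
\item If $\cP$ is proper and $\cP'$ is any family, then $R\cHom(\cP',\cP)$ has coherent cohomology on $Y$, and
\[\cHom(\cP',\cP)^\wedge_y=\varprojlim_j\Hom(\cP',\cP/\fm_y^j).\]
A bounded coherent complex $\cF$ lies in $\sC$ if and only if $\Phi_k(\cF)$ is finite dimensional for all $k\gg0$.
\item A nonzero coherent $\cF$ has $\dim\gr\cF\ge N$, with equality exactly when it is holonomic. In particular objects of $\sC^\hs$ have finite length.
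\item For $\cF\in\sC^\hs$ and a holonomic complex $\cF'$ on $Z$, the Euler characteristic of $R\Hom(\cF',\cF)$ depends only on $\cF'$ and $[\cF]$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) This follows from Serre vanishing on $\cM$ and Nakayama's lemma.

(2) The complex defining $\Ind\cV$ reduces modulo $\e$ to the Koszul complex of the regular sequence $\mu-\psi$.

(3) Resolve $\cP'$ by sums of the $\cG_k\boxtimes\cO_Y$, and use Nakayama's lemma and the properness of $\Lambda$. For the completion, apply (1) to the Rees family $\bigoplus_j\fm_y^j\cP$. If the support of $\gr\cF$ is not contained in $\Lambda$, its image in $\cA$ has positive dimension, and (1) gives infinite dimensional $\Phi_k(\cF)$.

(4) The cohomology sheaves of $R\cHom(\cF_\hbar,\cD_\hbar)$ are equivariant for $-\psi$, so they vanish if their reductions do. The usual comparison with $R\cHom(\gr\cF,\cO_{T^*Z})$ therefore applies. It shows that the least $j$ with $\mathcal Ext^j(\cF,\cD_Z)\ne0$ is the codimension in $T^*Z$ of the support of $\gr\cF$.

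(5) Averaging over $K$, we may assume $\cF'\in\sD$. The equivariant complex $R\Hom(\cF'_\hbar,\cF_\hbar)$ is perfect over $\CC[\e]$, so the Euler characteristic equals $\chi_\cM(\gr\cF',\gr\cF)$. By (4), $\gr\cF'$ has dimension at most $N$. It therefore pairs to zero with any properly supported sheaf of dimension less than $N$.
\end{proof}

\subsection{Serre duality}

\begin{prop}\label{p:CY}
Let $\cP,\cP'$ be bounded complexes of families over a smooth base, with $\cP$ proper. There is a functorial isomorphism
\[R\cHom(\cP,\cP')\cong R\cHom(\cP',\cP)^\vee[-2N].\]
\end{prop}
\begin{proof}
Let $a:K\times Z\to Z\times Z$ send $(g,z)$ to $(gz,z)$. Up to shift, the kernel of the identity functor of $\sD$ is the holonomic complex $\cK=a_*(e^\psi\boxtimes\cO_Z)$. We first show that it is a simple module.

Form the same direct image $\cK_\hbar$ over $\cD_\hbar$. The map $K\times\mu^{-1}(\psi)\to T^*Z\times T^*Z$ is a closed embedding, because $\cM$ is a separated space. So the derived reduction of $\cK_\hbar$ is a line bundle on the diagonal of $\cM$. The twisted cohomology groups of $\cK_\hbar$ on $\cY_0^2$ are those of induced modules on $\cY_0$, so they are bounded below by Lemma \ref{l:wt}.

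Resolve the line bundle by sums of sufficiently negative powers of $\cL\boxtimes\cL$, and lift the resolution step by step to a complex of induced modules mapping to $\cK_\hbar$. The cone vanishes by Nakayama's lemma. Hence $\cK$ lies in one degree and $\cK_\hbar$ is a lattice in it. Its cycle is the diagonal, with multiplicity one. By Corollary \ref{c:basic}(4) for $Z\times Z$, the module $\cK$ is simple.

By duality $a_!(e^\psi\boxtimes\cO_Z)$ is simple too. Its canonical map to $\cK$ is an isomorphism over $Z^\circ\times Z^\circ$, hence everywhere. Since $\dim\cY_0=N$, this says that the identity kernel is compact and that its dual is its shift by $[-2N]$. Thus $\sD$ is smooth and bimodule Calabi--Yau. The stated duality is the standard consequence \cite[Lemma 4.1]{Ke}, whose proof applies over a smooth base.
\end{proof}

\subsection{Hecke functors}
For $V\in\Rep((\dG)^I)$, let $H_V$ be the Hecke functor from $\sD$ to twisted $\cD$-modules on $\cY\times U^I$. For $V\in\Rep\dG$ and $x\in U$, let $H_{V,x}$ be its fiber at $x$.

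\begin{lemma}\label{l:exact}
The Hecke functors are $t$-exact on holonomic objects of $\sD$. For a holonomic module $\cF$ and $V\in\Rep\dG$, the module $H_V\cF$ is the intermediate extension of its restriction to any dense open subset of $U$.
\end{lemma}
\begin{proof}
Let $\cF$ be simple. By the decomposition and hard Lefschetz theorems \cite{Mo}, $H_{V,x}\cF$ is a sum of shifted simple modules, symmetric about degree $0$. The Lefschetz operator is obtained by applying $H_{V,x}$ to $c_1(\cL_0)\in\Ext^2(\cF,\cF)$. Ext groups on $Z$ vanish above degree $2\dim Z$. So the amplitude of $H_{V,x}\cF$ is bounded independently of $V$ and $\cF$.

Let $a$ be the largest integer such that some $H_{V,x}\cF$ has a simple summand $\cF'[-a]$. By adjunction $\cF[a]$ is a summand of $H_{V^*,x}\cF'$, and by symmetry so is $\cF[-a]$. Then $\cF[-2a]$ is a summand of $H_{V^*\ot V,x}\cF$. Hence $a=0$.

The suitably shifted $*$- and $!$-restrictions of $H_V\cF$ to each $x$ both equal $H_{V,x}\cF$. This gives the remaining assertions, and the case of several points follows by iteration.
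\end{proof}

The affine Hecke category at $0$ acts on $\sD$ on the right, commuting with the $H_V$ and with $F$. Its constructible objects are dualizable, so they preserve $\sC$ by Corollary \ref{c:basic}(3). The nearby cycles of $H_V\cF$ at $0$ are $\cF*Z_V$, where $Z_V$ is the central sheaf of \cite{Ga1}. This identification respects tensor products and monodromy.

\section{The moduli stack of connections}

\subsection{The stack $\cS$}
We regard the $f_j$ as invariant polynomials on $\frg^\vee$ as well. Let $X'\to X$ be the cover $t=v^{-m}$. Let $\cS$ classify $\mu_m$-equivariant $\dG$-bundles on $X'$ which descend near $t=0$, together with a connection over $U$ such that:
\begin{itemize}
\item at $t=0$ it has a logarithmic pole, with residue in the nilpotent cone $\cN$;
\item at $v=0$ it has the form $t\partial_t+v^{-d}\alpha(v)$, where $\alpha$ has no pole and $f_j(\alpha)\equiv v^{dd_j}f_j(\psi)\bmod v^d$ for all $j$.
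\end{itemize}
Put $\wt\cS=\cS\times_{[\cN/\dG]}[\wt\cN/\dG]$.

\begin{prop}\label{p:S}
\begin{enumerate}
\item Points of $\cS$ are irreducible connections with finite automorphism groups. A deformation of such a point over an Artinian ring is the same as a deformation of the connection on $U$ whose monodromy at $0$ lies in $\cU$.
\item The residue map $\cS\to[\cN/\dG]$ is smooth.
\item $\wt\cS$ is a smooth connected Deligne--Mumford stack of finite type and dimension $2N$. Its canonical bundle is torsion, and its fundamental group has order $|F|$.
\item $\cS$ is separated.
\item Taking Stokes data identifies the points of $\cS$ and $\cS_{\Bet}$ over Artinian rings, compatibly with $\exp:\cN\simeq\cU$. The stack $\cM^{0,\dG}_{\Bet,\psi}$ is classical and smooth.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Since $\alpha(0)$ is regular semisimple, the connection can be formally diagonalized at $v=0$. The congruence fixes its irregular part. The residue is $w$-invariant, hence zero, and all lifts of the elliptic element $w$ are conjugate. So there is a single formal model. It is irreducible, and its automorphisms form the finite group $(T^\vee)^w$, which preserves the lattice. Its adjoint connection has no de Rham cohomology, so the model is rigid. At $0$ we use Deligne's canonical extension.

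(2) Deformations of a connection $\s$ on the affine curve $U$ are unobstructed. The cokernel of the restriction of $H^1_{dR}(U,\Ad\s)$ to the punctured disc at $0$ embeds in $H^0_{dR}(U,\Ad\s)^*=0$.

(3) Let $\cM^\vee_{dR}$ be the de Rham space of \cite[\S3.1]{BBAMY} for the simply connected cover of $\dG$ and our irregular class. A connection in $\cS$ lifts uniquely to that cover with unipotent monodromy. The level structures of the lift at $\infty$ form a torsor under the $w$-fixed points of the maximal torus. Hence $\cM^\vee_{dR}\to\wt\cS$ is a finite \'etale Galois cover, of degree $\det(1-w)/|Z(G)|=|F|$.

By \cite[3.1.3--3.1.5 and Cor.~3.2.3]{BBAMY}, the space $\cM_{dR}^\vee$ is of finite type, smooth, symplectic, connected and of dimension $2N$. By the proof of \cite[Lemma 3.2.2]{BBAMY}, its open Birkhoff stratum is an affine space fibration over the flag variety of a Levi subgroup. So it is simply connected.

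(4) Let $\fo$ be a discrete valuation ring, and let $\OO$ be the local ring of $X_\fo$ at the generic point of the special fiber. Consider a generic isomorphism between two objects over $\fo$, and let $\lambda$ be the relative position of the two bundles over $\OO$. Both connections are integral, so the reduction of either one preserves the parabolic reduction determined by $\lambda$. By irreducibility $\lambda=0$. The isomorphism is now defined outside finitely many points of the regular surface $X'_\fo$, so it extends.

(5) Connections on $U$ which are regular singular at $0$ are equivalent to meromorphic germs at $\infty$. By the Malgrange--Sibuya theorem \cite{BV,BY}, germs formally isomorphic to the model are classified by torsors, on the circle of directions, under the sheaf of flat automorphisms of moderate growth. This holds over an Artinian ring $R'$ too, by applying it to the algebraic group $\dG(R')$. The stalks of the sheaf are Borel subgroups on the Stokes sectors, and the intersections of adjacent ones at the Stokes directions. Its torsors are therefore the points of $\cM(\beta)$, as in \cite[\S\S4.1, 4.3]{BBAMY}. Finally, the proof of (2) shows that $\cM(\beta)\to[\dG/\dG]$ is smooth over $\cU$.
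\end{proof}

Let $S$ be the coarse space of $\cS$. It is normal, irreducible and separated. Let $S^\circ$ be the locus where the residue is regular nilpotent. Its complement has codimension at least two. As $\dG$ is adjoint, points of $S^\circ$ have no automorphisms, so $\wt\cS\to S$ is an isomorphism over $S^\circ$.

\subsection{Integrality of opers}
Let $p_{-1}+\sum_j\CC p_j\subset\frg^\vee$ be the Kostant slice. We choose the $f_j$ to be its coordinates. Let $\fo$ and $\OO$ be as above, and let $0\neq h\in\fo$.

\begin{lemma}\label{l:int}
Let $\nabla$ be an $h$-connection on a $\dG$-bundle over $\OO$, whose reduction preserves no proper parabolic reduction. Suppose that it is generically isomorphic to $ht\partial_t+p_{-1}+\sum_ju_jp_j$. Then all $u_j$ lie in $\OO$, and the two are isomorphic over $\OO$.
\end{lemma}
\begin{proof}
The Borel reduction of the oper extends over $\OO$, and remains Griffiths transversal. If a simple root component of $\nabla$ vanished in the residue field, the reduction of $\nabla$ would preserve a maximal parabolic. So these components are units, and the Drinfeld--Sokolov normal form exists over $\OO$.
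\end{proof}

\subsection{Generalized eigencategories}
Let $\mathrm{Conn}$ be the Tannakian category of connections on $U$ which are regular singular and unipotent at $0$. Take nearby cycles at $0$ as fiber functor, and let $\Pi$ be the Tannakian group.

Call $\cF\in\sC^\hs$ \emph{lisse} if every $H_V\cF$ is an iterated extension of external products of objects of $\sC^\hs$ and $\mathrm{Conn}$. By Lemma \ref{l:exact}, the lisse objects form a Serre subcategory. For lisse $\cF$ and $V\in\Rep((\dG)^I)$, the group $\Pi^I$ acts on $\cF*Z_V$. So the excursion operators of V.~Lafforgue act on $\cF$.

For $\s\in\cS(\CC)$, let $\sC_\s^\hs$ consist of the lisse objects on which these operators have the generalized eigenvalue given by $\s$. Let $\sC_\s\subset\sC$ consist of the complexes with cohomology in $\sC_\s^\hs$. These categories are stable under the affine Hecke category.

Put $R=\wh\cO_{S,\s}$ and $\cS_\s=\cS\times_S\Spec R$, and define $\wt\cS_\s$ likewise. The fiber of the universal bundle at $0$ is a $\dG$-torsor over $\cS_\s$. Its total space is an affine scheme $\Spec\bO$.

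\begin{prop}\label{p:exc}
\begin{enumerate}
\item Elements of $(\bO\ot V)^{\dG}$ give natural morphisms $\cF\to\cF*Z_V$ on $\sC_\s^\hs$, compatibly with tensor products. The residue gives the logarithm of the monodromy of $Z_V$, up to a constant.
\item In particular $R$ acts on $\sC^\hs_\s$. On a Hecke eigenobject with eigenvalue $\Spec R'\to\cS_\s$, where $R'$ is Artinian, it acts through $R\to R'$.
\item $R\Hom(\sC_\s,\sC_{\s'})=0$ for $\s\not\simeq\s'$.
\end{enumerate}
\end{prop}
\begin{proof}
We use Drinfeld's construction; see \cite{LZ} and \cite[\S8]{AGKRRV}. Put $\wt\cF=\cF*Z_{\cO(\dG)}$. Then $\wt\cF*Z_V=\wt\cF\ot V$, so the action of $\Pi$ is given by matrices with entries in $\End\wt\cF$. By fusion, these entries generate a commutative $\dG$-algebra $\bO_\cF$, and define a homomorphism $\Pi\to\dG$ over it.

The entries for a faithful $V$ span a finite dimensional space, so $\bO_\cF$ is finitely generated. Its invariants are generated by the excursion operators. As $\s$ is irreducible, $\Spec\bO_\cF$ is an infinitesimal thickening of the orbit of $\s$. The trace on $V$ of the monodromy at $0$ equals $\dim V$, since it can be computed in the endomorphism ring $\CC$ of the unit of the affine Hecke category. Proposition \ref{p:S}(1) now gives an equivariant map $\bO\to\bO_\cF$. This proves (1) and (2).

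Since $U$ is an affine curve, $D^b(\mathrm{Conn})$ is a full subcategory of the derived category of $\cD_U$-modules. By the K\"unneth formula, excursion operators are defined on complexes with lisse cohomology, and commute with all morphisms between them. They separate irreducible connections, which gives (3).
\end{proof}

\section{Opers with moving singularities}\label{s:op}

\subsection{Main result on generators}
A proper family $\cP$ over a space \'etale over $S$ is called \emph{spectral} if, at each closed point $\s$ and for each $j$, the object $\cP/\fm_\s^j$ lies in $\sC_\s^\hs$ and its $R$-module structure is that of Proposition \ref{p:exc}. By Artin--Rees, subquotients of spectral families are spectral.

\begin{theorem}\label{th:gen}
For each $k\ge0$ there is an $F$-equivariant bounded complex of families $\cQ_k$ over $S$, with spectral cohomology in nonnegative degrees, such that $R\Gamma(S,\cQ_k)\cong\cG_k$.
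\end{theorem}

\subsection{Construction of the family}\label{ss:P}
Choose $l$ such that $H^1(X,\Ad\cE(l))=0$ for all $\cE\in\cY_0$. Let $n$ be $k$ times the rank of $H^0(X,\Ad\cE(l))$. The determinant of this bundle is $\cL_0^{-1}$. So an idempotent in the group algebra of the symmetric group cuts $\cL_0^{-k}$ out of $R\Gamma(X^n,\Ad\cE(l)^{\boxtimes n})$. The same idempotent cuts $\cG_k$ out of $R\Gamma(X^n,\cP)$, where
\[
\cP=\Ind\bigl(\cL_0^{1/2}\ot(\cL\cL_0^{-1})^{1/2-k}\ot\Ad\cE(l)^{\boxtimes n}\bigr).
\]
Here $\cL_0^{1/2}$ is the critical twist, and the second factor comes from a character of $\bI_0$. The torus $\Gm$ acts on $X^n$ by $x_i\mapsto s^mx_i$. The same formula over $\cD_\hbar$ defines an equivariant module $\cP_\hbar$ over $X^n\times\AA^1$.

Let $\Delta\subset X\times X^n$ be the union of the divisors $t=0$, $t=\infty$ and $t=x_i$. We use the following facts about localization at the critical level.

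\begin{enumerate}
\item[(O1)] The Feigin--Frenkel center at a point outside $\Delta$ acts on $\cP$. This gives commuting operators $u_j(t)$, regular outside $\Delta$, of order at most $d_j$ and with symbol $f_j(\varphi(t))$, where $\varphi$ is the Higgs field. They are the coefficients of an oper $\chi=t\partial_t+p_{-1}+\sum u_j(t)p_j$.
\item[(O2)] The restriction of $\cP$ to an Artinian subscheme of $X^n$ is the localization of an induced module at the points $0,\infty,x_i$. The Laurent expansions of the $u_j$ at these points are given by the center acting on that module. The center acts on Weyl modules through opers without monodromy \cite{FG}. It acts on the Verma module of weight $\lambda$ through regular singular opers whose residue has the invariants of $-\lambda-\rho$ \cite[Thm.~9.5.3]{Fr}.
\item[(O3)] Outside $\Delta$, this restriction is a Hecke eigenobject with eigenvalue $\chi$. The isomorphisms commute with the $u_j$ and with functions on the subscheme, and are compatible with tensor products.
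\end{enumerate}
Fact (O3) is the theorem of \cite[\S5]{BD}. Its proof takes place at the unramified point where the Hecke functor acts, and so allows any level structures and modules elsewhere. See \cite{Zhu,Fa,Yi} for its use with ramification.

Let $Y$ be the relative spectrum of the $\cO_{X^n}$-subalgebra of $\cEnd\,\cP$ generated by the coefficients of the $u_j$, after clearing their denominators. It is a closed subscheme of a vector bundle over $X^n$, and $\cP$ is a family over $Y$. The operators $\hbar^{d_j}u_j$ on $\cP_\hbar$ define $Y_\hbar\to X^n\times\AA^1$ in the same way.

\begin{lemma}\label{l:pt}
If $y\in Y$ is a closed point with $\cP/\fm_y\neq0$, then $\chi_y$ extends to a point of $\cS$.
\end{lemma}
\begin{proof}
Let $\mathbb V$ be the critical level module induced from $(\frj,\psi)$. The fiber of $\cP$ at a point of $X^n$ is filtered by localizations of products of $\mathbb V$ at $\infty$, an integral Verma module at $0$, and Weyl modules in $U$. By (O2), it remains to study $\mathbb V$; compare \cite{Yi}.

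Filter $\mathbb V$ by placing $\frg_{i/m}$ in degree $d+i$. Then $\gr\mathbb V=\cO(\psi+\frj^\vee)$. Every $\bJ$-orbit in $\psi+\frj^\vee$ meets $\psi+\frc_{<0}$, by the successive approximation in the proof of \cite[Prop.~2.11.1]{BBAMY}. The coordinates on $\psi+\frc_{<0}$ have degree greater than $d$. So endomorphisms of $\mathbb V$ of degree at most $d$ are scalars.

The coefficient of $t^i$ in $u_j$ has degree at most $dd_j-mi$, so it is a scalar for $i>\nu(d_j-1)$. If we replace $\psi$ by $c\psi$, this scalar is a polynomial in $c$ of degree at most $d_j$, and is homogeneous of degree $i/\nu$. It therefore vanishes unless $i=\nu d_j$, in which case it is given by the symbol. Thus
\[u_j=f_j(\psi)+O(t^{\nu(d_j-1)})\quad\text{at }\infty.\]
A gauge transformation by $\rho^\vee(v^{d})$ puts $\chi_y$ in the required form.
\end{proof}

\begin{lemma}\label{l:proper}
Suppose that $\chi|_{Y_{\mathrm{red}}}$ extends to a morphism $Y_{\mathrm{red}}\to\cS$. Then the family $\cP$ is proper over $Y$.
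\end{lemma}
\begin{proof}
Let $\wt Y\subset Y\times Y_\hbar$ be the closure of the graph of the action map $Y\times\Gm\to Y_\hbar$. This map sends $(y,\e)$ to the point with coordinates $\e^mx_i$ and
\[u'_j(t)=\e^{dd_j}u_j(\e^{-m}t).\]

Take $y\in Y(\fo)$ and a nonzero $\e$ in the maximal ideal of $\fo$. Substitute $\e v$ for $v$ in the corresponding object of $\cS(\fo)$, and multiply the connection by $\hbar$. The result is $\hbar t\partial_t+v^{-d}\alpha(\e v)$. It descends to an $\hbar$-connection over $\OO$, whose reduction is a Higgs field with invariants $f_j(\psi)$. This Higgs field is irreducible because $\psi$ is elliptic. By Lemma \ref{l:int}, $u'_j$ is integral and reduces to $f_j(\psi)$.

By the valuative criterion, $\wt Y\to Y\times\AA^1$ is proper, and $u_j'=f_j(\psi)$ at every point of $\wt Y$ with $\e=0$. Pull $\cP_\hbar$ back to $\wt Y$ and remove the $\e$-torsion. Modulo $\e$, the function $u'_j$ acts as $f_j(\varphi)$, so the reduction is supported over $\Lambda$. The direct image on $Y\times\AA^1$ is a lattice for $\cP$ with the same property.
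\end{proof}

\subsection{Proof of Theorem \ref{th:gen}}
We first construct a morphism $Y\to\cS$. The extensions of $\chi$ to an object of $\cS$ form a closed sub-ind-scheme of the Beilinson--Drinfeld Grassmannian of $X'$ along $\Delta$, which is ind-projective over $Y$. By Proposition \ref{p:S}(1), there is at most one extension over an Artinian point. So this ind-scheme is an increasing union of closed subschemes $Y_i\subset Y$.

The sheaf $\cO_Y$ acts faithfully on $\cP$. By generic freeness, $\cP/\fm_y\ne0$ on a dense open set. By Lemma \ref{l:pt} and the uncountability of $\CC$, some $Y_i$ contains $Y_{\mathrm{red}}$. So $\cP$ is proper, by Lemma \ref{l:proper}.

Fix $y\in Y$, with image $\s$. Apply (O3) to a Koszul complex on generators of $\fm_y^j$. Its cohomology is holonomic, so Lemma \ref{l:exact} shows that $\cP/\fm_y^j$ is an eigenobject outside $\Delta$. For $j=1$ this property extends over $U$, by intermediate extension. Hence $\cP/\fm_y^j\in\sC_\s^\hs$ for all $j$.

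Let $R_j$ be the image of $\cO_{Y,y}$ in $\End(\cP/\fm_y^j)$. As $\cP/\fm_y^j$ is lisse, the oper over $R_j$ has no monodromy at the $x_i\in U$. By Proposition \ref{p:exc}, its monodromy at $0$ lies in $\cU$. So $\Spec R_j$ lies in some $Y_i$. By Corollary \ref{c:basic}(3), $\wh\cO_{Y,y}$ embeds in $\varprojlim R_j$. Chevalley's lemma then shows that every Artinian subscheme of $Y$ lies in some $Y_i$.

Suppose that no $Y_i$ equals $Y$. The supports of the ideals of the $Y_i$ stabilize. At a generic point of the limiting support these ideals have finite length, so they stabilize to a nonzero ideal. The same holds at a very general closed point of that component, where it contradicts Krull's intersection theorem. So we obtain $Y\to\cS$.

The composite $\pi:Y\to S$ is proper, by Lemma \ref{l:int} with $h=1$. Let $\cQ_k$ be the summand of $R\pi_*\cP$ cut out by the idempotent of \S\ref{ss:P}. All the constructions commute with $F$.

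It remains to see that $R^i\pi_*\cP$ is spectral. Put $\cP'=\cP/\fm_\s^j$. By the theorem on formal functions, it is enough to show that $H^i(Y,\cP')$ lies in $\sC_\s^\hs$ and that the two actions of $R$ on it agree. The support of $\cP'$ is proper and affine over $X^n$, hence projective. For $b\gg0$ the object $\Gamma(Y,\cP'(b))$ lies in $\sC^\hs$. Having finite length, it embeds in a finite sum of objects $\cP'/\fm_y^{j'}$, so it has both properties by Proposition \ref{p:exc}(2). The terms of a \v Cech complex of $\cP'$ are filtered colimits of such objects. \qed

\subsection{Endomorphisms of the generators}\label{ss:BD}
Take $k=0$, so that $n=0$ and $\cP=\cG_0$. The reductions of the operators $\hbar^{d_j}u_j$ generate $\cO(\cA)=\cO(\cM)$. By Nakayama's lemma, $\End\cG_0=\cO(Y)$, and this ring has associated graded $\cO(\cA)$.

Fix $y_0\in Y$, and put $\cF_0=\cG_0/\fm_{y_0}$ and $\s_0=\pi(y_0)$. The object $\cF_0$ is $F$-equivariant. Since $f$ is flat, $\gr\cF_0$ is a line bundle on $f^{-1}(a_\psi)$, so $\mult\cF_0=1$. The Verma module at $0$ has weight $-\rho$, so the residue of the oper is $p_{-1}$. Hence $\s_0\in S^\circ$.

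\begin{lemma}\label{l:End}
For $k\gg0$ we have $\End\cG_k=\CC$.
\end{lemma}
\begin{proof}
Let $z$ be an endomorphism of the standard lattice $\cG_{k,\hbar}$, with reduction $\bar z\in\cO(\cA)$. By Nakayama's lemma, it suffices to show that $\bar z$ is constant.

Modulo $\hbar$, $z$ is an element of $\cO(\cA)[\e]/\e^d$. Lift this element to $z_0\in\End\cG_{0,\hbar}$. The operator $s\mapsto\hbar^{-1}(z_0s-sz)$ on $\Hom(\cG_{k,\hbar},\cG_{0,\hbar})$ reduces to an operator $\delta$ on $H^0(\cM,\cL^k)$. Over the variety $Z^\circ/K$ we are dealing with ordinary twisted differential operators, and we see that $\delta$ has order one, with symbol the Hamiltonian vector field of $\bar z$. In particular $\delta$ is $\cO(\cA)$-linear.

So on a general fiber of $f$, embedded by $\cL^k$, this vector field is the restriction of a linear vector field on projective space. It has a zero, by Borel's fixed point theorem. As the fiber is smooth, $d\bar z$ vanishes at the corresponding point of $\cA$. Hence $\bar z$ is constant.
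\end{proof}

\section{Proof of Theorem \ref{th:dR}}\label{s:proof}

\subsection{The blocks}
If $\cF\in\sC_\s$ and $\cP$ is spectral, then $R\cHom(\cF,\cP)$ is a coherent complex supported at $\s$. This follows from Propositions \ref{p:CY} and \ref{p:exc}(3), by taking derived fibers in a smooth ambient space.

\begin{prop}\label{p:dec}
We have $\sC=\bigoplus_\s\sC_\s$, and each $\sC_\s^\hs$ has finitely many simple objects.
\end{prop}
\begin{proof}
Let $\cF\in\sC^\hs$, and let $\cP$ be as in \S\ref{ss:P}. By Proposition \ref{p:CY}, $R\cHom(\cF,\cP)$ is coherent over $X^n$. So its support $Y'\subset Y$ is finite over $X^n$. For $b\gg0$, the finite length object $\Gamma(Y',\cP|_{Y'}(b))$ surjects onto all the nonzero objects $\cP/\fm_y$ with $y\in Y'$. Hence $\pi(Y')$ is finite.

Fix a finite set $I$ such that the $\cG_k$ with $k\in I$ generate $\sD$. We have shown that the complexes $R\cHom(\cF,\cQ_k)$, for $k\in I$, are supported on a finite set $\Sigma\subset S$. Let $\Xi$ be the finite set of simple constituents of the fibers of the $\cH^i\cQ_k$ at the points of $\Sigma$. Consider the triangles
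\[R\Gamma_\Sigma(\cQ_k)\to\cG_k\to R\Gamma(S\setminus\Sigma,\cQ_k).\]
The first term lies in the localizing subcategory generated by $\Xi$. The third is right orthogonal to $\Xi$ and to $\cF$. So the localization of any object away from $\Xi$ is right orthogonal to $\cF$. Applied to $\cF$ itself, this shows that $\cF$ lies in the subcategory generated by $\Xi$. Its constituents therefore belong to $\Xi$, and both assertions follow.
\end{proof}

Fix $\s$ with $\sC_\s\neq0$. For $k\gg0$, depending on $\s$, the functor $\Phi_k$ is exact and faithful on $\sC_\s^\hs$. For such $k$ put
\[
\cI=R\Gamma_{\{\s\}}(\cQ_k)[2N],\qquad A=\End\cI,\qquad \wh\cP=\varprojlim_j\Phi_k(\cP/\fm_\s^j).
\]
By Artin--Rees, $\cP\mapsto\wh\cP$ is an exact functor from spectral families to finite $R$-modules.

We use the following theorem of Iyama and Reiten \cite[\S3]{IR}. Let $B$ be a faithful finite algebra over a regular local ring $R_0$. The shift $[e]$ is a Serre functor on the bounded derived category of finite length $B$-modules if and only if $B$ is free over $R_0$, $\Hom_{R_0}(B,R_0)\cong B$ as bimodules, and $e=\dim R_0=\mathrm{gl.dim}\,B$. In that case finite $B$-modules which are free over $R_0$ are projective.

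\begin{prop}\label{p:A}
The object $\cI$ lies in degree $0$, and $R\End\cI=A$. The algebra $A$ is finite and torsion-free over $R$, has global dimension $2N$, and satisfies
\begin{equation}\label{sym}
R\Hom_R(A,\omega_R^\bullet)\cong A[2N]
\end{equation}
as bimodules. The functor $\Phi_k$ identifies $\sC_\s$ with the bounded derived category of finite length $A$-modules. Near $\s$ the complex $\cQ_k$ lies in degree $0$, and $\wh\cQ_k\cong A$. Finally, $\sC_\s\ne0$ for every $\s$.
\end{prop}
\begin{proof}
For $\cF\in\sC_\s$, Serre duality gives
\begin{equation}\label{I}
R\Hom(\cF,\cI)=R\Hom(\cF,\cG_k)[2N]=\Phi_k(\cF)^*.
\end{equation}
For $\cF\in\sC_\s^\hs$ this lies in degree $0$. The cohomology objects of $\cI$ are unions of objects of $\sC_\s^\hs$, so $\cI$ lies in degrees $\ge0$.

Let $\bar\cQ\in\sC_\s$ be the Koszul complex of $\cQ_k$ on a system of $2N$ parameters at $\s$. By \eqref{I}, $R\Hom(\cF,\bar\cQ)$ lies in degrees $[0,2N]$ for $\cF\in\sC_\s^\hs$. By duality, so does $R\Hom(\bar\cQ,\cF)$. Thus $\bar\cQ$ has no positive cohomology, and $\cQ_k$ lies in degree $0$ near $\s$. Local cohomology vanishes above degree $2N$, so $\cI$ lies in degree $0$.

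By \eqref{I}, $\cI$ is an injective cogenerator of the ind-completion of $\sC_\s^\hs$, and it receives no higher extensions from that category in $\sD$. Hence $R\End\cI=A$ and $\sC_\s=D^b(\sC_\s^\hs)$. Moreover
\[A=\Phi_k(\cI)^*=H^{2N}_\fm(\wh\cQ_k)^*\]
is finite over $R$, and $\sC_\s^\hs$ is the category of finite length $A$-modules.

Apply the theorem of Iyama and Reiten over a Noether normalization of the image of $R$ in $A$. It shows that this image has dimension $2N$. Since $R$ is a domain of that dimension, the image is $R$. The assertions on $A$ follow. The module $\wh\cQ_k$ has local cohomology only in degree $2N$, so local duality and \eqref{sym} give $\wh\cQ_k\cong A$.

In particular the support of $\cQ_k$ has dimension $2N$. It is closed, so it is all of $S$. Since $\sC_{\s_0}\ne0$, the last assertion follows.
\end{proof}

\begin{cor}\label{c:const}
We have $\cO(S)=\CC$, and $\cQ_k$ is indecomposable for $k\gg0$.
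\end{cor}
\begin{proof}
A function $g$ on $S$ acts on $\cG_k=R\Gamma(S,\cQ_k)$ by a scalar, by Lemma \ref{l:End}. By \eqref{I}, this scalar is $g(\s)$ for $k\gg0$. Comparing two points $\s$ shows that $g$ is constant.

A nonzero summand of $\cQ_k$ has nonzero local cohomology at some $\s$. Its global sections therefore receive a nonzero map from an object of $\sC_\s$. So a decomposition of $\cQ_k$ would give one of $\cG_k$.
\end{proof}

\subsection{The discriminant}
Take $k\gg0$. Let $\cQ$ be $\cH^0\cQ_k$ modulo torsion, let $\fE=\cEnd\,\cQ$, and let $E$ be the generic fiber of $\fE$. By Corollary \ref{c:basic}(3), the completion of $\fE$ at $\s$ is $\End_A\wh\cQ$.

The algebra $A\ot\Frac R$ is self-injective and has finite global dimension, so it is semisimple. Hence $E$ is semisimple. Moreover $\wh\cQ$ is a faithful $A$-module at every $\s$. To see this, take $k$ large enough for $\s_0$, and $k'$ large enough for both $\s_0$ and $\s$. Completing at $\s_0$ shows that each simple factor of the generic endomorphism algebra of $\cQ\oplus\cH^0\cQ_{k'}$ acts nontrivially on $\cQ$. Now complete at $\s$.

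\begin{prop}\label{p:disc}
For every $\s$, the $R$-algebra $A$ is separable at all primes of height one.
\end{prop}
\begin{proof}
By generic freeness, the torsion-free family $\cQ$ is flat over an open set $S^1\subset S^\circ$ whose complement has codimension at least two. At $\s\in S^1$ the module $\wh\cQ$ is free over $R$, hence projective over $A$. So $\fE$ is a vector bundle on $S^1$.

The fiber at $\s$ of the perfect complex $\cK=R\cHom(\cQ,\cQ)$ is $R\End_A(\wh\cQ/\fm)$. By the Koszul resolution, its cohomology is $\fE_\s\ot\bigwedge T_\s S$, where $T_\s S$ acts by Kodaira--Spencer classes. The product of these classes therefore gives an isomorphism $\fE\ot\omega^{-1}\cong\cH^{2N}\cK$ on $S^1$. Proposition \ref{p:CY} now gives
\[\fE^\vee\cong\fE\ot\omega_{S^1}^{-1}.\]
Since $\omega_{S^1}$ is torsion, so is $\det\fE$. Thus a power of the discriminant of the trace form of $\fE$ is a function on $S^1$. It extends to the normal space $S$, so it is constant by Corollary \ref{c:const}. It is nonzero because $E$ is semisimple. Hence $\fE$ is separable on $S^1$.

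Now let $\s$ be arbitrary, and let $\mathfrak p\subset R$ have height one. By \eqref{sym}, $A_{\mathfrak p}$ is a symmetric order of global dimension one. By \cite{IR}, there are no extensions between its distinct simple modules. So every faithful lattice is a progenerator, and $A_{\mathfrak p}$ is Morita equivalent to the separable algebra $(\End_A\wh\cQ)_{\mathfrak p}$.
\end{proof}

\subsection{Passing to the Springer resolution}

\begin{prop}\label{p:Spr}
There is a locally free separable algebra $\fA$ on $\wt\cS_\s$, with an action of $F$, such that $R\Gamma(\fA)=A$. The category $\sC_\s$ is equivalent to that of bounded coherent complexes of $\fA$-modules supported on the closed fiber. The central and Wakimoto functors correspond to tensor product by the tautological bundles.
\end{prop}
\begin{proof}
Arkhipov and Bezrukavnikov \cite{AB} construct a monoidal functor from $D^b\mathrm{Coh}([\mathfrak n^\vee/\dB])$ to the affine Hecke category. It sends $V\in\Rep\dG$ to $Z_V$, the tautological endomorphism to the logarithm of monodromy, and $\cO(\lambda)$ to the Wakimoto sheaf $J_\lambda$. It is built from an additive functor into perverse sheaves by a Verdier quotient, so it exists at the level of dg categories. In particular $\Rep\dB$ acts on $\sD$.

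Let $\mathsf T\simeq\mathrm{Perf}(A)$ be the thick closure of $\cI$. By minimal injective resolutions, it consists of the bounded complexes $\cI'$ with cohomology in the ind-completion of $\sC_\s^\hs$, such that $R\Hom(\cF,\cI')$ is finite dimensional for all $\cF\in\sC_\s$. So $\mathsf T$ contains $\sC_\s$ and is stable under $\Rep\dB$.

Let $\fA$ be the internal endomorphism algebra of $\cI$. It is the $\dB$-equivariant dg algebra with
\[R\Gamma(\dB,\fA\ot M)=R\Hom(\cI,\cI*M),\qquad M\in\Rep\dB.\]
By the Barr--Beck theorem, taking derived invariants is an equivalence
\begin{equation}\label{BB}
\{\dB\text{-equivariant right }\fA\text{-modules}\}\simeq D(A).
\end{equation}
The analogous algebra for $\Rep\dG$ maps to $\fA$, and lies in degree $0$ because the central functors are exact. So Proposition \ref{p:exc} gives a map of equivariant dg algebras $\bO\to\fA$. Using right multiplication, we view $\fA$ as a complex on the flag bundle $[\Spec\bO/\dB]$ over $\cS_\s$. It has three properties.
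\begin{itemize}
\item It is bounded and coherent. Indeed, all its twists by $\Rep\dB$ have finite cohomology over $R$, and we can resolve the diagonal of the flag variety.
\item Its cohomology sheaves are modules on $\wt\cS_\s$. Indeed, the map $\cO(\frg^\vee)\to\bO\to H^0\fA$ given by the residue factors through $\cO(\mathfrak n^\vee)$.
\item It lies in degrees $\le0$. For dominant $\lambda$, the sheaf $J_{-\lambda}$ is a $!$-extension from an affine cell, so convolution with it is left $t$-exact. By \eqref{I},
\[R\Gamma(\fA\ot V\ot\cO(\lambda))=\Phi_k(\cI*Z_{V^*}*J_{-\lambda})^*\]
lies in degrees $\le0$. Now take $\lambda$ sufficiently ample.
\end{itemize}

The Grothendieck dual $\mathbb D\fA$ is again a right $\fA$-module. Its global sections are $A[2N]$, by \eqref{sym}. So \eqref{BB} gives $\mathbb D\fA\cong\fA[2N]$. On the other hand, $\fA$ lies in degrees $\le0$ and has support of dimension at most $2N$, so $\mathbb D\fA$ lies in degrees $\ge-2N$. Hence $\fA$ lies in degree $0$, and $\mathbb D\fA$ in degree $-2N$. Thus $\fA$ is maximal Cohen--Macaulay on the regular stack $\wt\cS_\s$, that is, a vector bundle.

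Generically, $\fA$ is generated by $\bO$ and $A$, which commute by naturality. As $\fA$ is torsion-free, $\bO$ is central in it. We also have $\fA^\vee\ot\omega\cong\fA$. So a power of the discriminant of $\fA$ is a global function, that is, an element of $R$. It is a unit at all primes of height one by Proposition \ref{p:disc}, hence a unit. So $\fA$ is separable.

Finally, \eqref{BB} matches complexes of finite length with bounded coherent complexes supported on the closed fiber. The group $F$ acts because $\cI$ is $F$-equivariant.
\end{proof}

\subsection{Multiplicity one}

\begin{lemma}\label{l:F0}
The object $\cF_0$ of \S\ref{ss:BD} is simple.
\end{lemma}
\begin{proof}
Since $\s_0\in S^\circ$, Proposition \ref{p:Spr} shows that $A$ is a product of matrix algebras over $R$. The endomorphism ring of the completion of $\cG_0$ at $y_0$ is the local ring $\wh\cO_{Y,y_0}$. So this completion belongs to one factor, and all constituents of $\cF_0$ are isomorphic. But $\mult\cF_0=1$.
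\end{proof}

\begin{prop}\label{p:one}
The algebra $E$ is central simple over $\CC(S)$. Hence $\fA$ is an Azumaya algebra.
\end{prop}
\begin{proof}
As $\wt\cS$ need not be simply connected, we work $F$-equivariantly. Let $L$ be the center of the crossed product $E\rtimes F$. Its base change to $\Frac R$ is the generic fiber of the center of the separable algebra $\fA\rtimes F$. So the normalization of $\wt\cS$ in $L$ is a finite \'etale cover. We claim that $L$ is a field.

Let $e\in L$ be a primitive idempotent. At each $\s$ it lies in $A\rtimes F$. It therefore acts on every torsion-free equivariant spectral family: it acts on the generic fiber, and integrality can be checked on completions. Any equivariant spectral family is locally a quotient of a torsion-free one, since $\wh\cQ_k\cong A$ for $k\gg0$. So $e$ acts on all of them.

Families belonging to different idempotents have no equivariant derived morphisms between them, as one checks on derived fibers at closed points. Hence the equivariant complexes $\cQ_k\ot\theta$, for characters $\theta$ of $F$, split according to the idempotents. By Corollary \ref{c:const}, each belongs to a single idempotent when $k\gg0$.

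The simple equivariant object $\cF_0$ also belongs to a single idempotent $e_0$. By Lemma \ref{l:section} and Corollary \ref{c:basic}(1), every character of $F$ occurs in $\Phi_k(\cF_0)$ for $k\gg0$. By \eqref{I}, every $\cQ_k\ot\theta$ then belongs to $e_0$. But $L$ acts faithfully on the generic fiber of $\bigoplus_\theta\cQ\ot\theta$. So $e_0=1$, which proves the claim.

The cover is thus connected, and Proposition \ref{p:S}(3) gives $[L:\CC(S)]\le|F|$. This degree is the number of simple $F$-equivariant objects of $\sC_{\s_0}^\hs$. The objects $\cF_0\ot\theta$ are $|F|$ distinct ones, so there are no others. Inducing an arbitrary simple object of $\sC^\hs_{\s_0}$ to an equivariant one, we see that it must be $\cF_0$. So $A$ is a single matrix algebra at $\s_0$, and the center of $E$ is $\CC(S)$.
\end{proof}

\subsection{End of the proof}
It remains to split $\fA$. Fix $\s$, take $k$ large enough for $\s$ and $\s_0$, and write $\dim E=a^2$. For $\s'\in S^\circ$, let $\cF_{\s'}$ be the unique simple object of $\sC^\hs_{\s'}$. Where $\cQ$ is flat, its fiber is $\cF_{\s'}^{\oplus a}$. It is flat at $\s_0$, where $\mult\cF_0=1$. So its general fiber has multiplicity $a$.

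Let $P$ be the sum of the projective covers of the simple $A$-modules, each taken with the multiplicity of the corresponding object along $\Lambda_0$. Then
\[\dim\Hom_A(P,\Phi_k\cF)=\mult\cF\qquad\text{for all }\cF\in\sC_\s^\hs.\]
Pull $\cQ$ back to a smooth curve mapping to $S$, whose image passes through $\s$ and a general point, and remove the torsion. The fiber over $\s$ has multiplicity $a$. Since $\wh\cQ\cong A$, it follows that $\Hom_A(P,A)$, and hence $P$, has rank $a$ over $R$.

Therefore $P\ot_A\fA$ is a vector bundle of rank $a$ which is a module over the Azumaya algebra $\fA$ of rank $a^2$. It splits $\fA$. Theorem \ref{th:dR} now follows from Propositions \ref{p:dec} and \ref{p:Spr}. \qed

\section{Microlocal sheaves on $\Fl_\psi$}\label{s:micro}

\subsection{The category of microlocal sheaves}\label{ss:mush}
Let $Q=K\rtimes\Gm$ act on $W=Z\times\AA^1$, where $K$ translates the last coordinate $x$ through $\psi$, and $\Gm$ scales it with weight $d$. Let $\eta$ be the coordinate dual to $x$, and put $\Omega=\{\eta\ne0\}\subset T^*W$.

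The construction of \cite[\S5]{BBAMY} takes $Q$-equivariant microlocal sheaves on $\Omega$. Since the weight is $d$, the corresponding open part of $T^*[W/Q]$ is $[\cM/\mu_d]$. The category $\muSh(\cM)$ consists of the sections of the same sheaf of categories over the \'etale cover $\cM$. Equivalently, $\Rep\mu_d$ acts on $\muSh([\cM/\mu_d])$ through the local systems $\eta^{j/d}$, and $\muSh(\cM)$ is the category of modules over $\cO(\mu_d)$.

Fourier transform in $x$, followed by restriction to $\eta=1$, identifies the $Q$-equivariant $\cD_W$-modules on which $\partial_x$ is invertible with the equivariant category $\sD^{\mu_d}$. The object induced from $\cF\in\sD$ corresponds to $\cF^\sharp$, with $\partial_x=\hbar^{-1}$ and $x=\hbar^2\partial_\hbar$. Every object of $\sD^{\mu_d}$ is a summand of an induced one.

On this side $\Rep\mu_d$ acts by convolution along $x$ with Kummer sheaves. Such a convolution preserves regularity. Microlocally on $\Omega$ its kernel is supported on the diagonal, and it is tensor product with $\eta^{j/d}$.

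Let $\sE$ and $\wh\sE$ be the sheaves of convergent and formal microdifferential operators on $\PP\Omega=(T^*Z\times\AA^1)^{an}$. By $\Gm$-equivariance, a lattice $\cF_\hbar$ is stable under $x$, and modulo $\hbar$ the operator $x$ acts by a function on $T^*Z$. So $\cF_\hbar$ generates a lattice in $\wh\sE\ot\cF^\sharp$, with reduction $(\cF_\hbar/\hbar)^{an}$. In particular, the characteristic cycle of $\cF^\sharp$ on $\Omega$ is the pullback of $d$ times the cycle of $\gr\cF$.

\subsection{Automatic regularity}

\begin{prop}\label{p:reg}
For $\cF\in\sC^\hs$, the $\cD_W$-module $\cF^\sharp$ is regular holonomic.
\end{prop}
\begin{proof}
The module $\cF^\sharp$ is holonomic. Take the regular holonomic module with the same de Rham complex. It is $Q$-equivariant, and has the same characteristic cycle by Kashiwara's index theorem. Inverting $\partial_x$ preserves regularity, so we obtain a regular object of $\sD^{\mu_d}$. Let $\cF'$ be the underlying object of $\sD$. Then $\cF'^\sharp$ is regular, and comparing cycles gives $\cF'\in\sC^\hs$ and $[\cF']=d[\cF]$.

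The functor $\cF\mapsto\cF^\sharp$ has a left adjoint on holonomic complexes. So Corollary \ref{c:basic}(5) gives
\begin{equation}\label{num}
d\cdot\chi R\Hom(\cH,\cF^\sharp)=\chi R\Hom(\cH,\cF'^\sharp)
\end{equation}
for every holonomic complex $\cH$ on $W$.

Suppose that $\cF^\sharp$ has an irregular simple constituent, and choose one whose support has maximal dimension. Choose a smooth open part of this support on which all constituents of $\cF^\sharp$ and $\cF'^\sharp$ restrict to complexes of connections, and which avoids the other supports of irregular constituents. By the curve criterion \cite{De}, there is a smooth curve $C$ mapping to it on which our constituent is irregular.

By Deligne's index formula, the Euler characteristic of a connection on $C$ is its rank times $\chi(C)$, minus its total irregularity. Apply \eqref{num} to a point of $C$ and to $C$ itself. It shows that the restriction of $\cF^\sharp$ to $C$ has virtual irregularity zero. But all irregular constituents that contribute have the same support, so they contribute with the same sign. This is a contradiction.
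\end{proof}

\subsection{Algebraization}
Call a coherent $Q$-equivariant $\wh\sE$-module \emph{good} if it is supported over $\Lambda$ and has a $Q$-stable lattice.

\begin{lemma}\label{l:GAGA}
For $\cF,\cF'\in\sC$, the map
\[R\Hom_{\cD_W}(\cF'^\sharp,\cF^\sharp)\to R\Hom_{\wh\sE}(\wh\sE\ot\cF'^\sharp,\wh\sE\ot\cF^\sharp)\]
is an isomorphism. Every good module comes from an object of $(\sC^\hs)^{\mu_d}$.
\end{lemma}
\begin{proof}
Let $\sN$ be good, with lattice $\sN_0$. The complex $R\Hom(\cG_k^\sharp,\sN)$ is the $\mathrm{Lie}\,Q$-cohomology of $R\Gamma(\sN\ot\cL^{k-1/2})$, summed over $d$ linearizations of the line bundle. Filter $\sN$ by the $\hbar^j\sN_0$. After taking $\frk$-cohomology, the sheaves involved are pulled back from the compact space $\Lambda$, by the Poincar\'e lemma along the contractible $K$-orbits. So the induced filtration is exhaustive and complete.

Its $j$-th quotient is the cone of the Euler operator, shifted by $dj$, on
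\[R\Gamma(\cM^{an},\sN_0/\hbar\ot\cL^{k-1/2}).\]
This space is finite dimensional, so the quotient vanishes for $|j|\gg0$. Thus $R\Hom(\cG_k^\sharp,\sN)$ is finite dimensional.

For $\sN=\wh\sE\ot\cF^\sharp$, the algebraic complex has a filtration with the same quotients, by GAGA. That filtration is finite by Lemma \ref{l:wt}. Since $\cF'$ lies in the thick closure of the $\cG_k$, the first assertion follows.

For general $\sN$ and $k\gg0$, Serre vanishing lets us lift homogeneous generators of $\sN_0/\hbar\ot\cL^{k-1/2}$ to homogeneous $K$-invariant sections. We get a surjection $\wh\sE\ot(\cG_k^\sharp)^{\oplus b}\to\sN$. Let $\cF_1\in\sD^{\mu_d}$ be the quotient of $(\cG_k^\sharp)^{\oplus b}$ by the largest subobject which maps to zero in $\sN$. Then $\Hom(\cG_l^\sharp,\cF_1)$ embeds in the finite dimensional space $\Hom(\cG_l^\sharp,\sN)$ for every $l$. So $\cF_1\in\sC^{\mu_d}$, by Corollary \ref{c:basic}(3).

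The kernel of $\wh\sE\ot\cF_1\to\sN$ is again good. Repeating the construction presents $\sN$ as the cokernel of a map $\wh\sE\ot\cF_2\to\wh\sE\ot\cF_1$. This map is algebraic by the first assertion.
\end{proof}

\subsection{Proof of Theorem \ref{th:micro}}
We use the following known facts.
\begin{enumerate}
\item For regular holonomic modules, $R\cHom$ is the same over $\sE$, over $\wh\sE$, and over the ring $\sE^\infty$ of operators of infinite order \cite[Thm.~6.1.3]{KK}. The last of these is the direct image on $\PP\Omega$ of $\mu hom$ between the de Rham complexes \cite{KS,An}.
\item A regular holonomic $\sE$-module has a canonical lattice \cite[Thm.~5.1.6]{KK}.
\item Complex constructible microlocal sheaves have a perverse $t$-structure. Its heart is equivalent to the category of regular holonomic $\sE$-modules, compatibly with the usual Riemann--Hilbert correspondence \cite{An,Wa,CKNS}.
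\end{enumerate}

The de Rham functor followed by microlocalization is a $t$-exact, $\Rep\mu_d$-linear functor
\[\sC^{\mu_d}\to\muSh_\Lambda([\cM/\mu_d]).\]
By Proposition \ref{p:reg}, Lemma \ref{l:GAGA} and (1), it is an isomorphism on non-equivariant Hom complexes. Taking homotopy invariants for $Q$ shows that it is fully faithful.

A perverse object of the target corresponds by (3) to an equivariant regular holonomic $\sE$-module $\sN$. By (2), $\wh\sE\ot\sN$ is good. By Lemma \ref{l:GAGA}, it is isomorphic to $\wh\sE\ot\cF$ for some $\cF\in(\sC^\hs)^{\mu_d}$. Since $\cF$ is regular, (1) gives $\sN\cong\sE\ot\cF$. So the image of the functor contains the heart, which generates the target. The functor is therefore an equivalence. Passing to modules over $\cO(\mu_d)$ gives the theorem. \qed

\subsection{Proof of Theorem \ref{th:main}}\label{ss:end}
For simply connected $G$, combine Theorems \ref{th:dR} and \ref{th:micro} with Proposition \ref{p:S}(5). Here we use that $D^b_\s$ depends only on the formal completion along the fiber over $\s$.

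For general almost simple $G$, the stack $\cY$ is a disjoint union of copies of the one for the simply connected cover, indexed by $\pi_1(G)$. The Betti stack is a $Z(\dG)$-gerbe over the one for the adjoint group. Its coherent sheaves decompose according to the characters of $Z(\dG)$, which again form the group $\pi_1(G)$. Each character is carried by a line bundle $\cO(\lambda)$, so all the summands are equivalent. The theorem follows. \qed

\end{document}
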